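# Global classical solutions of the Landau–Coulomb and Krieger–Strain equations for the optimal class of initial measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonzero nonnegative measure $\mu$ on $\mathbb R^3$ with $\int(1+|v|)^{-1}d\mu<\infty$, other than a point mass, is the initial datum of a global classical solution of the homogeneous Landau–Coulomb equation. The mass, energy and entropy of $\mu$ may all be infinite. Both conditions on $\mu$ are necessary. The same holds for the Krieger–Strain equation, with point masses allowed. For Landau data not carried by a line, we also find the optimal local smoothing rates.

## 1. Introduction

Write $z=v-w$, $r=|z|$, $\sigma=z/r$, $\Pi(z)=\mathrm{Id}-\sigma\otimes\sigma$ and $\rho=\langle v\rangle=(1+|v|^2)^{1/2}$. A star denotes evaluation at $w$. We study
$$\partial_tf=q:=\operatorname{div}\int_{\mathbb R^3}A(z)\,(f_*\nabla f-f\nabla f_*)\,dw=(A*f):D^2f+c_Af^2\tag{1}$$
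in two cases:

- **(L)** the Landau–Coulomb equation, with $A=\Pi(z)/r$ and $c_A=8\pi$;
- **(KS)** the isotropic equation of Krieger and Strain [10], with $A=\mathrm{Id}/r$ and $c_A=4\pi$.

Put $M_k(f)=\int\rho^kf$ and $N=M_{-1}$, and likewise for measures.

### Previous results

Gualdani and Guillen [6] treated radially decreasing data in $L^1\cap L^p_{\rm weak}$, $p>6$. They proved global existence for (KS) and a blow-up criterion for (L).

Guillen and Silvestre [7] then showed that the Fisher information decreases along (L), which gives global smooth solutions for regular data with Maxwellian decay. This was extended to:

- weighted $L^{3/2}$ data [5] and weighted $H^{-1/2}$ data [8];
- data with finite entropy and $M_{18}<\infty$ [2];
- data with finite entropy and $M_5<\infty$, by Ji [9].

Most recently, Xu [13] proved a priori weighted Fisher and $L^\infty$ bounds that depend only on mass, energy and entropy. He does not carry out the passage to an existence theorem. His hypotheses are those under which Villani [12] constructed weak solutions.

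For (KS), Bowman and Ji [1] proved global existence for bounded data with finite Fisher information and sufficiently many moments. For hard potentials, where the kernel is not singular, measure data are treated by Fournier and Heydecker [4].

All the Coulomb results above need finite mass, energy and entropy, except [6], which needs radial monotonicity. Solutions of infinite mass are listed as an open direction in [5].

### New results

A *classical solution* is a function $f\ge0$ on $(0,\infty)\times\mathbb R^3$ such that all $\partial_v^\beta f$ and $\partial_t\partial_v^\beta f$ are continuous, $N(f(t))$ is bounded on each interval $(0,T]$, and the nondivergence form of (1) holds pointwise.

**Theorem 1.** *Let $\mu\neq0$ be a nonnegative Radon measure on $\mathbb R^3$ with*
$$\int\frac{d\mu(v)}{1+|v|}<\infty .$$
*In case (L), assume that $\mu$ is not a point mass. Then (1) has a strictly positive classical solution $f$ with the following properties.*

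*(a) If $k\ge-1$ and $M_k(\mu)<\infty$, then $M_k(f(t))$ is bounded on bounded time intervals. Moreover $\int\psi f(t)\to\int\psi\,d\mu$ as $t\to0$ for every continuous $\psi$ with $|\psi|\le C\rho^k$.*

*(b) Mass is conserved if $M_0(\mu)<\infty$, and momentum if $M_1(\mu)<\infty$. In case (L), energy is conserved if $M_2(\mu)<\infty$.*

**Both hypotheses are necessary.** By lower semicontinuity, the initial trace of any classical solution has $N(\mu)<\infty$. Indeed, if $N(\mu)=\infty$, then $\operatorname{tr}(A*\mu)\equiv+\infty$. If $\mu$ is a point mass at $v_0$ in case (L), then (b) forces $\int|v-v_0|^2f(t)=0$.

**Theorem 2.** *In case (L), assume also that $\mu$ is not carried by a line. Then for each $R$, each $1\le p\le3$ and all small $t>0$, the solution above satisfies*
$$\int_{B_R}\frac{|\nabla f(t)|^2}{f(t)}\le\frac Ct,\qquad \|f(t)\|_{L^p(B_R)}\le Ct^{-\frac32(1-\frac1p)},\qquad \frac1t\int_t^{2t}\|f(s)\|_{L^\infty(B_R)}\,ds\le Ct^{-3/2},$$
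*with $C=C(\mu,R)$. For (L), all these exponents are optimal.*

Theorems 1 and 2 do not use the results of [13]. Combining our construction with those results removes their entropy hypothesis.

**Corollary 3.** *In case (L), if $M_2(\mu)<\infty$, the solution of Theorem 1 is bounded on $[t_0,T]\times\mathbb R^3$ for all $0<t_0<T$.*

Fournier's uniqueness theorem [3] then applies from any positive time. We do not claim uniqueness from $t=0$.

### Method

We use Villani's idea [12] of controlling close collisions by the entropy dissipation. The main new steps are:

1. A weighted entropy inequality whose constants are *polynomial* in the entropy, although the ellipticity can be exponentially small (§4).
2. A lemma that reduces entropy of size $K$ to $O(\log^4K)$ within time $K^{-7}$ (§5). Iterating it reaches measure data.
3. A choice of scale that makes these estimates global in time with no conserved quantity (§7).

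Smoothness comes from a weighted Fisher inequality (§6). It builds on the lifting of [7], its isotropic version [1], and the Riccati argument of [9]. Comparing a matrix weight with a collision-invariant scalar weight also appears in [13]. Our inequality needs no mass, energy or entropy bound.

## 2. Preliminaries

Constants $c,C$, and those implicit in $\lesssim$, are absolute unless stated otherwise.

### Quoted results

Besides linear parabolic theory [11], we use two facts.

**(F1)** Let $f_0$ be smooth and positive, with finite Fisher information. If $f_0$ lies below a Maxwellian, (L) has a global smooth solution with datum $f_0$. It stays below a Maxwellian and is Schwartz for $t>0$, locally uniformly in time [7, Theorem 1.2]. If $f_0$ is bounded and has all moments, (KS) has a global smooth solution. It conserves mass and is bounded on bounded time intervals [1, Theorems 1.2 and 1.3].

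**(F2)** Every smooth even function $G$ on $S^2$ satisfies [7]
$$\int_{S^2}e^G\big(|D_\sigma^2G|^2+|\nabla_\sigma G|^2\big)\ge\frac{19}4\int_{S^2}e^G|\nabla_\sigma G|^2 .$$

### Regular solutions

Let $\mathcal M=e^{-|v|^2}$ for (L) and $\mathcal M=e^{-\rho}$ for (KS). Apply (F1) to $f_0=h+\varepsilon\mathcal M$, where $0\le h\in C_c^\infty$ and $\varepsilon>0$.

On bounded time intervals, $|(A*f):D^2\mathcal M|\le C_f\mathcal M$; for (L), use $\Pi(z)v=\Pi(z)w$. By the maximum principle, $f$ is comparable to $\mathcal M$ there.

For $t>0$ the derivatives of $f$ grow at most polynomially. For (KS), this follows from rescaled interior Schauder estimates, since $A*f\approx\rho^{-1}\mathrm{Id}$. Interpolation on unit balls gives $|\partial_v^\beta f|\le C_{f,\beta,\eta}\mathcal M^{1-\eta}$ for every $\eta>0$. Hence $f$ times any polynomial in $\log f$ and its derivatives decays exponentially.

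We call such a solution *regular* after a positive time shift, and also after the scaling
$$f\mapsto\Lambda f(\Lambda t,Rv),\qquad \Lambda,R>0,\tag{2}$$
which preserves (1). In §§3–6, $f$ is regular, so there are no boundary terms at infinity. We write
$$g=\log f,\qquad \xi=\nabla g,\qquad F=ff_* .$$

### Splitting the kernel

We have $A=\alpha(r)\sum_{k=1}^3b_k\otimes b_k$ with $\alpha=r^{-\gamma}$. Here $\gamma=3$, $b_k=e_k\times z$ for (L), and $\gamma=1$, $b_k=e_k$ for (KS).

Fix a radially nonincreasing cutoff $\chi$, equal to $1$ on $B_{1/2}$ and supported in $B_1$. Take it to be the fourth power of a smooth function, so that $|\nabla\chi|+|D^2\chi|\lesssim\chi^{1/2}$. For $0<\delta\le\frac12$ set
$$\alpha_1=(r^2+\delta^2\chi(z/\delta))^{-\gamma/2},\qquad \alpha_0=\alpha-\alpha_1 .$$
This splits $A=A_0+A_1$ and $q=q_0+q_1$. The kernel $A_0\ge0$ is supported in $\{r\le\delta\}$ and increases with $\delta$. Also $|D^jA_1|\lesssim(\delta+r)^{-1-j}$.

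Put $\bar A=A_1*f$. Since $\rho_*\le\rho(1+r)$,
$$|D^j\bar A|\lesssim\delta^{-1-j}N\rho\quad(j\le2),\qquad q_1=\operatorname{div}(\bar A\nabla f-f\operatorname{div}\bar A).\tag{3}$$
We use the weak forms
$$\int\psi q_0=-\frac12\iint FA_0(\xi-\xi_*)\cdot(\nabla\psi-\nabla\psi_*),\qquad \int\psi q_1=\int f\,(\bar A:D^2\psi+2\operatorname{div}\bar A\cdot\nabla\psi).\tag{4}$$

### Functionals

Let $\zeta=\chi(v/4)$, and set
$$m=\int\zeta f,\qquad V=\iint\zeta\zeta_*Fr^2 .$$
For (KS) put $\lambda=m$. For (L) put
$$\lambda=\min_{\text{lines }\ell}\int\zeta\,\operatorname{dist}(v,\ell)^2f .$$
For a unit vector $e$ we have $r^2\Pi(z)e\cdot e=\operatorname{dist}(w,v+\mathbb Re)^2$. Hence in both cases, for every $\delta$,
$$A*f\ge\bar A\ge c\lambda\rho^{-3}\,\mathrm{Id}.\tag{5}$$

Fix a smooth $\omega>0$, equal to $1$ on $B_{20}$ and to $|v|^{-4}$ outside $B_{21}$. Let $\bar\omega=(\omega+\omega_*)/2$, and define
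$$E=\int\omega\,(f\log f-f+1)\ge0,\qquad I=\int\rho^{-7}f|\xi|^2,$$
$$D=\iint\bar\omega FA_0(\xi-\xi_*)\cdot(\xi-\xi_*),\qquad J=\int\omega f\,\bar A\xi\cdot\xi .$$
In $D$ and $J$ the splitting is made at a small absolute scale $\delta_0$, fixed in Lemma 6. By (5), $J\ge c\lambda I$.

## 3. Transport of mass

**Lemma 4.** *Let $k\ge-1$ and $L\ge1$. Suppose that $|\nabla\psi|\le\rho^{k-1}$, $|D^2\psi|\le\rho^{k-2}$, and $\nabla\psi=0$ on $\{\rho<L\}$. Then*
$$\Big|\int\psi q_0\Big|\le C_k\delta^{1/2}M_kD^{1/2}\quad(\delta\le\delta_0),\qquad \Big|\int\psi q\Big|\le C_kL^{-1/3}M_k\,(N+D^{1/2}).$$

*Proof.* Constants may depend on $k$. For $r\le\delta$ we have $|\nabla\psi-\nabla\psi_*|^2/(r\bar\omega)\lesssim\delta\rho^k\rho_*^k$. The first bound follows from (4) and Cauchy–Schwarz.

Since $\operatorname{div}A_1$ is odd,
$$\int\psi q_1=\iint F\big[A_1:D^2\psi+\operatorname{div}A_1\cdot(\nabla\psi-\nabla\psi_*)\big].$$
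The first term in the bracket is $O((\delta L)^{-1}\rho^k\rho_*^{-1})$. The second vanishes unless $\max(\rho,\rho_*)\ge L$.

If $r\le\frac12\max(\rho,\rho_*)$, the second term obeys the same bound, by the mean value theorem. Otherwise $r^2\gtrsim L\max(\rho,\rho_*)$, and it is $O(L^{-1}(\rho^k\rho_*^{-1}+\rho_*^k\rho^{-1}))$.

Thus $|\int\psi q_1|\lesssim(\delta L)^{-1}M_kN$. Take $\delta=\delta_0L^{-2/3}$. ∎

Define
$$X(t)=\int_0^t(N+D^{1/2})\,ds .$$
By Gronwall's lemma, for $\psi$ as in Lemma 4,
$$M_k(t)\le M_k(0)e^{C_kX(t)},\qquad \Big|\int\psi\,(f(t)-f(0))\Big|\le L^{-1/3}M_k(0)\big(e^{C_kX(t)}-1\big).\tag{6}$$
Taking $\psi$ to be a multiple of $\rho^k(1-\chi(v/2L))$ gives
$$\int_{|v|>2L}\rho^kf(t)\le\int_{|v|>L}\rho^kf(0)+C_kL^{-1/3}M_k(0)e^{C_kX(t)}.\tag{7}$$

## 4. A weighted entropy inequality

Let $\Theta=\int\rho^{-4}f(1+|g|)^4$.

**Lemma 5.** *(i) If $K\ge2$, $m\ge\frac12$ and $E\le K$, then $\lambda\ge e^{-CK}$.*

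*(ii) $E+\Theta\le C(1+N)\log^4(2+N+I)$.*

*Proof.* (i) Only (L) needs proof. Let $S$ be the part of $B_4$ within distance $s$ of a line, and let $H=e^{1+8K}$. Splitting at $f=H$ gives
$$\int_Sf\le CHs^2+\frac{K}{\log H-1}=CHs^2+\frac18 .$$
For $s^2=1/(8CH)$ this is at most $\frac14$. So $\lambda\ge s^2/4$.

(ii) We have $E\lesssim1+\Theta$. Sobolev's inequality gives $\|\rho^{-7}f\|_3\lesssim I+N$. Let $H=2+\|\rho^{-7}f\|_3^3$, and split the integral $\Theta$ into three regions.

- Where $f\le1$, the integrand is $O(\rho^{-4})$.
- Where $1<f\le H\rho^{21}$, it is $O(\rho^{-1}f\log^4H)$.
- Elsewhere it is at most $Cf^2\le Cf^3\rho^{-21}/H$, whose integral is bounded. ∎

**Lemma 6.** *At any time when $m\ge\frac12$, $N\le K$ and $E\le K$, with $K\ge2$,*
$$E'+c(D+J)\le CK^7 .$$

*Proof.* We have $E'=\int\omega gq$. Split at $\delta=\delta_0$.

*The far part.* By (3),
$$\int\omega gq_1=-J-\int f\operatorname{div}(\omega\operatorname{div}\bar A)+\int(fg-f)\operatorname{div}(\bar A\nabla\omega)+\int fg\operatorname{div}\bar A\cdot\nabla\omega\le-J+C(N^2+N\Theta).$$

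*The near part.* Use (4) and
$$\nabla(\omega g)-\nabla(\omega g)_*=\bar\omega(\xi-\xi_*)+\tfrac12(\omega-\omega_*)(\xi+\xi_*)+g\nabla\omega-g_*\nabla\omega_* .$$
Let $\kappa=(1-\chi(v/16))\rho^{-6}$, which vanishes on $B_8$. For $r\le1$ we have $(\omega-\omega_*)^2\lesssim r^2\kappa\bar\omega$ and $|\nabla\omega|^2\lesssim\kappa\bar\omega$. Young's inequality and symmetry give
$$\int\omega gq_0\le-\tfrac14D+C_1(S+U),$$
where
$$S=\iint F\kappa r^2A_0(\xi+\xi_*)\cdot(\xi+\xi_*),\qquad U=\iint\frac{\chi(z)}{r}\,\kappa\,hf_*,\qquad h=f(1+g^2).$$

In $S$, write
$$A_0(\xi+\xi_*)\cdot(\xi+\xi_*)=A_0(\xi-\xi_*)\cdot(\xi-\xi_*)+4A_0\xi\cdot\xi_* .$$
Integrate the last term by parts in both $v$ and $w$. The kernel $r^2A_0$ is Lipschitz, with second derivatives $O(1/r)$. Therefore
$$S\le C_2\delta_0^2D+C\iint_{r\le\delta_0}F\,(\kappa/r+\rho^{-6})\le C_2\delta_0^2D+C(U+N^2).$$
The constants $C_1,C_2$ do not depend on $\delta_0$. Fix $\delta_0\le\frac12$ with $C_1C_2\delta_0^2\le\frac18$.

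*The term $U$.* Here we use diffusion in only two directions. For all nonzero $a,a'$,
$$\Pi(a):\Pi(a')=1+\cos^2\angle(a,a')\ge1.\tag{8}$$
For $u\in B_4$ and $|v|\ge8$, put $\Pi_u=\Pi(v-u)$. By (8), $\operatorname{div}_v(\Pi_u\sigma)\ge1/r-C$.

Multiply this by $\chi(z)\kappa hf_*$ and integrate by parts in $v$. Since $\nabla h=(1+g)^2f\xi$ and $\int_{r\le1}f_*\,dw\lesssim N\rho$, we get
$$U\lesssim N\int_{|v|\ge8}\rho^{-5}f(1+|g|)^2(1+|\Pi_u\xi|)\,dv .$$
Average in $u$ against the probability measure $\zeta f(u)\,du/m$. Since $m\ge\frac12$, the average of $|\Pi_u\xi|^2$ is at most $C\rho\,\bar A\xi\cdot\xi$ for $|v|\ge8$. By Cauchy–Schwarz,
$$U\lesssim N\Theta+N\Theta^{1/2}J^{1/2}.$$

*Conclusion.* We have shown that
$$E'+\tfrac18D+\tfrac12J\le CK^2(1+\Theta).$$
By Lemma 5(i), $I\le e^{CK}J$. By Lemma 5(ii), the right side is then at most
$$CK^3\big(K^4+\log^4(2+J)\big)\le\tfrac14J+CK^7 .\qquad∎$$

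**Lemma 7.** *Let $K$ exceed a large absolute constant. Suppose that $m\ge\frac34$, $N\le K/2$ and $E\le K/2$ at time $s$. Then $m\ge\frac12$, $N\le K$ and $E\le K$ on $[s,s+K^{-7}]$, and*
$$\int_s^{s+K^{-7}}(D+J)\,dt\le CK,\qquad X(s+K^{-7})-X(s)\le CK^{-3}.$$

*Proof.* Consider the maximal initial subinterval on which the three bounds hold. There Lemma 6 gives $E\le K/2+C$ and $\int(D+J)\le CK$. So $X$ increases by at most $K^{-6}+CK^{-3}$.

By Lemma 4 with $k=-1$ and $L=1$, both $m$ and $N$ change by at most $CK^{-2}$. For large $K$ the three bounds therefore remain strict, and the subinterval is the whole interval. ∎

## 5. Reduction of the entropy

**Lemma 8.** *In the setting of Lemma 7, assume in case (L) that $V\ge1/K$ on $[s,s+K^{-7}]$. Then at some time $s'$ in this interval,*
$$I(s')\le K^C,\qquad E(s')\le C(1+N(s'))\log^4K .$$

*Proof.* Put $\tau=K^{-7}$. All time integrals are over $[s,s+\tau]$. We have $\int\lambda I\lesssim\int J\lesssim K$. By Lemma 5(ii), it therefore suffices to show that $\int\lambda\ge K^{-C}$. This is immediate for (KS), so consider (L).

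A minimizing line for $\lambda$ passes through the barycenter of $\zeta f$, and so meets $B_4$. The functions $\zeta\operatorname{dist}(\cdot,\ell)^2$ for such lines are bounded in $C^2$. Thus $\lambda$ is Lipschitz in $t$, and at almost every time
$$\lambda'=\int\psi q,\qquad\psi=\zeta d^2,$$
where $d$ is the distance to a minimizing line at that time. If $e$ is the direction of this line, then
$$|D^2\psi-2\zeta\Pi(e)|+|\nabla\psi|\lesssim\zeta^{1/2}d .$$

Split $q$ at a scale $\delta\le\delta_0$. By (8), $\int\zeta f\,\bar A:\Pi(e)\ge cV$. Also $\int\zeta^{1/2}d\,f\lesssim(N\lambda)^{1/2}$. So (3), (4) and Lemma 4 give
$$\lambda'\ge\frac cK-C\delta^{-2}K^{3/2}\lambda^{1/2}-C\delta^{1/2}KD^{1/2}.$$

Multiply by $s+\tau-t$ and integrate. Since $\lambda\ge0$ and $\int D^{1/2}\lesssim K^{-3}$,
$$\frac{c\tau^2}{2K}\le\int\lambda+C\delta^{-2}K^{3/2}\tau\int\lambda^{1/2}+C\delta^{1/2}K^{-2}\tau .$$
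Choose $\delta=c'K^{-12}$, with $c'$ so small that the last term is at most half the left side. Since $\int\lambda^{1/2}\le(\int\lambda)^{1/2}$, we obtain $\int\lambda\ge K^{-C}$. ∎

## 6. Fisher information without moments

Let
$$\varphi=\rho^{-30},\qquad\Phi=\int\varphi f|\xi|^2,\qquad Z=1+|\xi|+|D^2g|^{1/2}.$$

**Proposition 9.** *Suppose that $N\le K$ and $\lambda\ge1/K$ on $[0,T]$. Then on $(0,T]$,*
$$\Phi'+c_K\int\rho^{-33}fZ^4\le C_K,\qquad \Phi(t)\le C_K(1+t^{-1}).$$

*Proof.* Split $q$ at a small absolute scale $\delta$, chosen in Step 3. Then $\Phi'=T_0+T_1$, where
$$T_i=\int\varphi\,(2\xi\cdot\nabla q_i-|\xi|^2q_i).$$
We show that $T_0$ is bounded above by terms of degree less than four in $Z$, while $T_1$ controls $Z^4$.

**Step 1: an identity for $T_0$.** In Steps 1–3, $\nabla$ is the gradient on $\mathbb R^6$. Set
$$L_k=b_k\cdot(\nabla_v-\nabla_w),\qquad G=\log F,\qquad p=\nabla G,\qquad u_k=L_kG,$$
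$$Y_k=\alpha_0Fu_k,\qquad W=\operatorname{diag}(\varphi\,\mathrm{Id},\varphi_*\mathrm{Id}).$$
The vector field $L_k$ has a constant antisymmetric Jacobian $B_k$, which is zero for (KS). We have $q_0=\sum_k\int L_kY_k\,dw$. Dropping the index $k$ inside sums, symmetry gives
$$T_0=\sum_k\iint\Big[Wp\cdot\nabla(LY)-\tfrac12(Wp\cdot p)\,LY\Big].$$

Let $\dot W=LW+WB-BW$. From $\nabla L=L\nabla-B\nabla$ we get $Lp=\nabla u+Bp$. Hence
$$L(Wp)-BWp=W\nabla u+\dot Wp,\qquad L(Wp\cdot p)=2Wp\cdot\nabla u+\dot Wp\cdot p .$$
Integrate by parts along $L$, and insert $\nabla Y=F(\nabla(\alpha_0u)+\alpha_0up)$. This gives
$$T_0=-\sum_k\iint F\Big[(W\nabla u+\dot Wp)\cdot\nabla(\alpha_0u)+\tfrac12\alpha_0u\,\dot Wp\cdot p\Big].\tag{9}$$

There are no boundary terms at $r=0$. For (L), the fields are tangent to $\{r=\text{const}\}$, and $\nabla Y$ and $\nabla LY$ are $O(r^{-2})$. For (KS), $\nabla Y=O(r^{-1})$ and $D^2Y=O(r^{-2})$.

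**Step 2: error terms.** Let $y=(v+w)/2$ and $\bar\varphi=\varphi(y)$. Put
$$\mathcal G=\alpha_0\sum_k\Big(|\nabla u|^2+\frac{u^2}{r^2}\Big),\qquad \mathcal R=\Big((Z+Z_*)^{7/2}+\frac{|p|^2}r\Big)1_{r\le\delta}.$$
Call a quantity *negligible* if its modulus is at most $\iint\bar\varphi F(C\delta\,\mathcal G+C_\delta\mathcal R)$, with $C$ independent of $\delta$.

Let $b=r$ for (L) and $b=1$ for (KS), so that $\alpha b^2=1/r$. For $r\le\delta$,
$$|W-\bar\varphi\,\mathrm{Id}|\lesssim r\bar\varphi,\qquad|\dot W|\lesssim b\bar\varphi,\qquad|u|\lesssim b|p|,\qquad|\nabla u|\lesssim(Z+Z_*)^2 .$$
Also $|\alpha_0'+\gamma\alpha_0/r|=|\alpha_1'+\gamma\alpha_1/r|\le C_\delta/r\le C_\delta(\alpha_0+1)$. Hence
$$\nabla(\alpha_0u)=\alpha_0\Big(\nabla u-\frac{\gamma u}r\nabla r\Big)+O\big(C_\delta(\alpha_0+1)|u|\big).$$

The errors in (9) are controlled by the pointwise bounds
$$(\alpha_0+1)|u||\nabla u|+b|p|\,|\nabla(\alpha_0u)|\le C_\delta\big(\mathcal G^{1/2}\mathcal R^{1/2}+\mathcal R\big),$$
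$$\alpha_0|u|\,b|p|^2=\Big(\frac{\alpha_0u^2}{r^2}\Big)^{1/3}\big(\alpha_0^2r^2b^3|u|\big)^{1/3}|p|^2\lesssim\mathcal G^{1/3}|p|^{7/3}\lesssim\mathcal G^{1/3}\mathcal R^{2/3}.$$
Replacing $W$ by $\bar\varphi\,\mathrm{Id}$ in the remaining term costs at most $C\delta\bar\varphi\mathcal G$.

Write $[\![h]\!]=\iint\bar\varphi F\alpha_0h$. By Young's inequality, $T_0=-\Gamma$ up to a negligible term, where
$$\Gamma=\sum_k\Big[\!\!\Big[|\nabla u|^2-\frac{\gamma u}r\nabla u\cdot\nabla r\Big]\!\!\Big]=\sum_k\Big[\!\!\Big[\tfrac12|\nabla_yu|^2+2|\nabla_zu|^2-\frac{2\gamma}r\,u\,\partial_ru\Big]\!\!\Big].$$

**Step 3: coercivity of $\Gamma$.** Put
$$H=\sum_k[\![|\nabla_zu|^2]\!],\qquad H_1=\sum_k[\![(\partial_ru)^2]\!],\qquad H_0=\sum_k[\![u^2/r^2]\!].$$
For fixed $y$ and $r$, the function $G$ is even in $\sigma$, so (F2) applies.

*Case (L).* Here $\sum u_k^2=4|\nabla_\sigma G|^2$ and $\sum|\nabla_\sigma u_k|^2=4(|D_\sigma^2G|^2+|\nabla_\sigma G|^2)$. Thus
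$$H\ge H_1+\tfrac{19}4H_0 .$$

*Case (KS).* Here $(u_k)_k=2\nabla_zG$. Write $\nabla_zG=a\sigma+\tau$, with $a=\partial_rG$ and $\tau=r^{-1}\nabla_\sigma G$. Then
$$|D_z^2G|^2=a_r^2+2|\tau_r|^2+r^{-4}|D_\sigma^2G|^2+2r^{-2}a^2+2r^{-3}a\,\Delta_\sigma G .$$
Integration by parts on the sphere, using $\nabla_\sigma a=\tau+r\tau_r$, gives
$$\int_{S^2}Fa\,\Delta_\sigma G=-r^2\partial_r\int_{S^2}F|\tau|^2+\int_{S^2}F\,(r^2\tau\cdot\tau_r-r|\tau|^2).$$
Together with (F2), this yields
$$\int_{S^2}F|D_z^2G|^2\ge\int_{S^2}F\Big(a_r^2+\frac{2a^2}{r^2}+2|\tau_r|^2+\frac{2\tau\cdot\tau_r}r+\frac{7|\tau|^2}{4r^2}\Big)-\frac2r\,\partial_r\int_{S^2}F|\tau|^2 .$$
The expression in parentheses is at least $\frac34(|\partial_r\nabla_zG|^2+r^{-2}|\nabla_zG|^2)$.

Integrate against $\bar\varphi\alpha_0r^2\,dr\,dy$, and integrate the last term by parts in $r$. Since $\tau=O(r)$ and $|(r\alpha_0)'|\le C_\delta$, that term is bounded in modulus by $C_\delta\iint_{r\le\delta}\bar\varphi F|\tau|^2r^{-2}$. This is negligible, because
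$$\frac{|\tau|^2}{r^2}\le(\alpha_0+C_\delta)\frac{|\tau|^2}r\le C_\delta\big(\mathcal G^{1/2}\mathcal R^{1/2}+\mathcal R\big).$$
So $H\ge\frac34(H_1+H_0)$ up to a negligible term.

*Both cases.* Up to negligible terms, we have shown that $\gamma\sqrt{H_0H_1}\le\frac34H$ and $H_0\le2H$. It follows that
$$T_0\le-(c-C\delta)\iint\bar\varphi F\mathcal G+C_\delta\iint\bar\varphi F\mathcal R .$$
Fix $\delta<c/C$. To remove the singularity in $\mathcal R$, use $2/r=\operatorname{div}_v\sigma$ and integrate by parts:
$$\iint\bar\varphi\,\chi(z)F\frac{|p|^2}r\lesssim\iint_{r\le1}\bar\varphi F(Z+Z_*)^3 .$$
By symmetry and $\int_{r\le1}f_*\,dw\lesssim N\rho$, we conclude that
$$T_0\le CN\int\rho^{-29}fZ^{7/2}.\tag{10}$$

**Step 4: the far part.** Write $q_1=\operatorname{div}(f\eta)$, with $\eta=\bar A\xi-\operatorname{div}\bar A$. Integration by parts gives
$$T_1=-2\sum_{i,j}\int f\,\partial_j\eta_i\,(\varphi\,\partial_{ij}g+\xi_j\partial_i\varphi)-\int f\,(\eta\cdot\nabla\varphi)|\xi|^2 .$$
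By (3) and (5),
$$T_1\le-c\lambda\int\rho^{-33}f|D^2g|^2+CN\int\rho^{-29}fZ^3.\tag{11}$$

Next,
$$\int\rho^{-33}f|\xi|^4=-\int f\operatorname{div}(\rho^{-33}|\xi|^2\xi)\lesssim\int\rho^{-33}f\,(|\xi|^2|D^2g|+|\xi|^3).$$
Thus $Q:=\int\rho^{-33}fZ^4$ satisfies $Q\lesssim\int\rho^{-33}f|D^2g|^2+N$.

Hölder's inequality gives $\int\rho^{-29}fZ^{7/2}\le Q^{7/8}N^{1/8}$. So (10) and (11) imply $\Phi'+c_KQ\le C_K$.

Finally $\Phi^2\le NQ$. Hence $\Phi'\le-c_K\Phi^2+C_K$, which gives the bound on $\Phi(t)$. ∎

## 7. Proof of Theorem 1

By (2) we may assume that $\mu(B_1)\ge1$. In case (L) we may also assume that $V(\mu)>0$, and that $\lambda(\mu)>0$ if $\mu$ is not carried by a line.

Mollify $\mu|_{B_n}$ at scale $1/n$, add $\mathcal M/n$, solve by (F1), and make a sufficiently small time shift. This gives regular solutions $f_n$ such that
$$\int\psi f_n(0)\to\int\psi\,d\mu$$
for all continuous $\psi$ with $|\psi|\lesssim\rho^k$, whenever $M_k(\mu)<\infty$. In particular, the tails of $\rho^kf_n(0)$ are uniformly small.

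Below, $n$ is large and $f=f_n$. Constants may depend on $\mu$ but never on $n$.

**Step 1: the initial layer.** By (6) there are $\varepsilon_0,N_0,\nu>0$ such that
$$X(t)\le\varepsilon_0\quad\Longrightarrow\quad m(t)\ge\tfrac34,\quad N(t)\le N_0,\quad\text{and, for (L), }V(t)\ge\nu.\tag{12}$$
Here we used that $V$ is a polynomial in the moments of $\zeta f$.

Let $j\ge j_0$, where $j_0=j_0(\mu)$ is large. Suppose that $X(s_j)\le\varepsilon_0/2$ and $E(s_j)\le2^{j-1}$ at some time $s_j$. Lemma 7 with $K=2^j$ gives
$$X(s_j+2^{-7j})\le X(s_j)+C2^{-3j}\le\varepsilon_0 .$$
By (12) and Lemma 8, there is $s_{j-1}\in[s_j,s_j+2^{-7j}]$ with
$$I(s_{j-1})\le2^{Cj},\qquad E(s_{j-1})\le C(1+N_0)j^4\le2^{j-2}.$$

Since $E(f_n(0))<\infty$, we can start this downward induction at time $0$ from any sufficiently large index. The increments of time and of $X$ are bounded by geometric series:
$$s_j\le2^{-7j},\qquad X(s_j)\le C2^{-3j}\le\varepsilon_0/2 .$$
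So the induction continues down to $j_0$, and $X(2^{-7j})\le C2^{-3j}$ for every $j\ge j_0$. This proves that
$$X(t)\le Ct^{3/7}\qquad(t\le2^{-7j_0}).\tag{13}$$
It also shows that for each $t_0>0$ there is a time $s=s(n)\le t_0$ with
$$X(s)\le\varepsilon_0,\qquad I(s)\le C(t_0).\tag{14}$$

**Step 2: arbitrary times.** Fix $0<2t_0<T$ and take $s$ as in (14). For $R\ge4$ set
$$m_R=\int_{B_R}f(s)\in[\tfrac34,\,2RN_0],\qquad a(R)=\int\frac{f(s,v)}{\max(R,|v|)}\,dv .$$
Then $a'(R)=-m_R/R^2$ and $a(R)\ge3/(4R)$. By (7) with $k=-1$, $a(R)\to0$ as $R\to\infty$, uniformly in $n$.

Given a large $R_1$, we can therefore choose $R_2$, independent of $n$, with $a(R_2)\le a(R_1)/3$. There is then some $R\in[R_1,R_2]$ with
$$Ra(R)\le m_R\log^2R .$$
Otherwise $-a'/a<1/(R\log^2R)$ on $[R_1,R_2]$, which would give $\log3\le1/\log R_1$.

Rescale:
$$\tilde f(t,v)=\Lambda f(s+\Lambda t,Rv),\qquad\Lambda=R^3/m_R\ge R^2/(2N_0).$$
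At time $0$, the solution $\tilde f$ satisfies
$$m\ge1,\qquad N\le Ra(R)/m_R\le\log^2R,\qquad I\le2R^9C(t_0).$$
For $R_1$ large, Lemma 5(ii) gives $E(\tilde f(0))\le C\log^6R$. So Lemma 7 applies to $\tilde f$ with $K=\log^7R$. In the original variables it covers a time interval of length
$$\Lambda K^{-7}\ge\frac{R^2}{2N_0\log^{49}R},$$
which exceeds $T$ if $R_1$ is large enough.

On this interval $\lambda(\tilde f)\ge e^{-CK}$, by Lemma 5(i). So (5) and Proposition 9 apply to $\tilde f$.

Now undo the scaling. The parameters $R,\Lambda,K$ are bounded above and below independently of $n$. The dissipation $D$ of $\tilde f$ controls that of $f$, because $A_0$ increases with $\delta$ and $\omega(v)\lesssim\omega(v/R)$. With constants depending only on $\mu,t_0,T$, we obtain
$$X(T)+\int_{t_0}^TD\,dt\le C,\tag{15}$$
and, on $[2t_0,T]$,
$$\int_{B_{4R_2}}f\ge c,\qquad A*f\ge c\rho^{-3}\,\mathrm{Id},\qquad\Phi\le C.\tag{16}$$

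**Step 3: compactness.** Work locally in $(0,\infty)\times\mathbb R^3$. By (16) and Sobolev's inequality, $f_n$ is bounded in $L^\infty_tL^3_v$. By (6) and (15), $N(f_n)$ is bounded.

Hence $A*f_n$ is bounded and uniformly elliptic, and $\nabla(A*f_n)$ is bounded in $L^\infty_tL^p_v$ for every $p<\infty$. The De Giorgi–Nash–Moser estimates [11, Ch. III, §§8 and 10], applied to the divergence form of (1), give uniform local Hölder bounds for $f_n$.

For $v\in B_{L/4}$, write
$$A*f_n=A*\big(\chi(\cdot/L)f_n\big)+A*\big((1-\chi(\cdot/L))f_n\big).$$
The first term is at least as regular as $f_n$ is on $B_L$. The second term and all its $v$-derivatives are bounded. They are also $C^{1/2}$ in time, uniformly in $n$, by (15) and Lemma 4 with $k=-1$.

Interior Schauder estimates [11, Ch. IV], applied to (1) and its $v$-derivatives, now give uniform local Hölder bounds for all $\partial_v^\beta f_n$ and $\partial_t\partial_v^\beta f_n$. A subsequence converges locally uniformly, with these derivatives, to a function $f$.

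By (7) and (15), the tails of $\rho^kf_n(t)$ are small uniformly in $n$ and $t\le T$, whenever $M_k(\mu)<\infty$. Taking $k=-1$ gives $A*f_n\to A*f$. So $f$ is a classical solution.

By (16), $f(t)\not\equiv0$ for every $t>0$. The strong maximum principle then gives $f>0$.

For $\psi\in C_c^2$ and small $t$, (6) and (13) give
$$\Big|\int\psi f(t)-\int\psi\,d\mu\Big|\le C_\psi t^{3/7}.$$
Together with (6) and the uniform tail bounds, this proves (a). The tail bounds also let us pass to the limit in the conservation laws for $f_n$, which proves (b). ∎

## 8. Proofs of Theorem 2 and Corollary 3

**The upper bounds.** Here $\lambda(\mu)>0$. By (6) and (13), there is an interval $[0,t_1]$, independent of $n$, on which $\lambda(f_n)\ge c$ and $N(f_n)\le N_0$. For $t\le t_1/2$, Proposition 9 gives
$$\Phi(f_n(t))+\int_t^{2t}\!\!\int\rho^{-33}f_n|\nabla\log f_n|^4\le\frac Ct .$$
This bound passes to the limit and gives the Fisher estimate. Sobolev's inequality and interpolation with $L^1(B_R)$ give the $L^p$ estimates.

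The Gagliardo–Nirenberg inequality $\|h\|_\infty\le C_R\|h\|_{L^4}^{1/4}\|h\|_{W^{1,4}}^{3/4}$ on $B_R$, applied to $h=f^{1/4}$, gives
$$\|f\|_{L^\infty(B_R)}\le C\Big(1+\int_{B_R}f|\xi|^4\Big)^{3/4}.$$
Jensen's inequality in time gives the last estimate.

**Optimality for (L).** Take $\mu=\delta_{v_1}+\delta_{v_2}+\delta_{v_3}$, with noncollinear points $v_i\in B_1$. Choose a smooth $\psi$ that equals $|v-v_i|^2$ near each $v_i$, is positive elsewhere, and equals $1$ outside a ball. Let $Y(t)=\int\psi f_n(t)$.

Split $q$ at a small fixed $\delta$. If $r\le\delta$, one of two things happens:

- Both $v$ and $w$ lie near the same $v_i$. Then $\Pi(z)(\nabla\psi-\nabla\psi_*)=2\Pi(z)z=0$.
- Both lie in $\{\psi\ge c\}$.

Since $\nabla\psi$ has compact support, (4) and Cauchy–Schwarz give $|\int\psi q_0|\le CD^{1/2}Y$. Also $|\int\psi q_1|\le C$.

By Gronwall's lemma and (13), $Y(t)\le C(Y(0)+t)$ for small $t$. In the limit, $\int\psi f(t)\le Ct$.

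The total mass is $3$. So three balls of radius $C\sqrt t$ together carry mass at least $2$. Hölder's inequality gives
$$\|f(t)\|_{L^p(B_2)}\ge c\,t^{-\frac32(1-\frac1p)}\qquad(1\le p\le\infty).$$
Taking $p=3$ and using Sobolev's inequality gives $\int_{B_2}|\nabla f|^2/f\ge c/t$ for small $t$. ∎

**Proof of Corollary 3.** We use [13, Theorem 1.1]. It states that a smooth, rapidly decaying solution of (L) with normalized mass, momentum and energy, and with initial entropy at most $H$, is bounded by $C(H,\tau,T)$ on $[\tau,T]\times\mathbb R^3$.

At the time $s\le t_0$ given by (14), the splitting in the proof of Lemma 5(ii) gives
$$\int f_n\log_+f_n\le C(t_0)\big(1+M_2(f_n)\big).$$
The mass, momentum and temperature of $f_n$ converge to those of $\mu$. The limiting temperature is positive, because $\mu$ is not a point mass.

After a translation and the scaling (2), the quoted theorem therefore bounds $f_n$ on $[2t_0,T]\times\mathbb R^3$, uniformly in $n$. Let $n\to\infty$. ∎
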